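# High-dimensional CLT: Limited Independence, Moments and Large Deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Central limit theorems (CLTs) over rectangles allow the dimension $p$ to be exponentially large, but they require the summands to be independent or to follow a specified dependence structure. We show that independence within small groups is enough. If any $k$ of the random vectors $X_1,\dots,X_n\in\mathbb R^p$ are independent, then the probability that their sum lies in a rectangle differs from its value under full independence by at most $C\log^2(epk)/\sqrt k$. No assumption is made on moments, covariances or $n$. The dependence on $k$ is optimal up to the logarithm, and $k$ must grow at least like $\log p$. To our knowledge, earlier results needed $k$ to be polynomial in $p$. We also obtain a high-dimensional method of moments: for an arbitrary correlation matrix, agreement of mixed moments up to an order $k\gg\log^3p$ implies Gaussian approximation over all rectangles, together with a Cramér-type large deviation. As applications, we show that polylogarithmic independence fools every polytope on the Boolean cube and suffices for the bootstrap.

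## 1. Introduction

Let $X_1,\dots,X_n$ be random vectors in $\mathbb R^p$ and put $S_n=X_1+\dots+X_n$, with any normalization absorbed into the summands. Simultaneous inference rests on approximating $\mathbb P(S_n\in A)$ for $A$ in the class $\mathcal A^{re}$ of rectangles.

For independent summands, Chernozhukov, Chetverikov and Kato (2017) proved a Gaussian approximation with error $(\log^7(pn)/n)^{1/6}$. Kuchibhotla, Mukherjee and Banerjee (2018) lowered the power of $\log p$ for $\ell_\infty$ balls in favourable cases, added non-uniform and Cramér-type versions, and proposed dependent summands as a next step. The independent case is now essentially understood. For bounded observations the error is of order $\log^{3/2}(ep)/\sqrt n$, up to $\sqrt{\log n}$, whatever the covariance matrix (Chernozhukov, Chetverikov, Kato and Koike, 2026). See also Aronow and Lopatto (2026) and Lopes and Masini (2026).

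These proofs compare one summand with a Gaussian vector while holding the others fixed. They therefore use the joint law of the entire sample. In dimension one, the method of moments of Chebyshev and Markov needs much less. It applies, for instance, to *$k$-wise independent* summands, meaning that any $k$ of them are independent. A fixed $k$ does not give a CLT (Bradley and Pruss, 2009), but a slowly growing $k$ does. This raises the question studied here: **how many observations at a time, or how many moments, determine the law of a maximum of $p$ sums?**

The question has a long history in the theory of pseudorandomness, where $X_i=\varepsilon_iv_i$ for random signs $\varepsilon_i$ and fixed vectors $v_i$. The event $\{S_n\in A\}$ is then a polytope in the cube. For error $\epsilon$, the following is known.

- For $p=1$, it suffices that $k$ be of order $\epsilon^{-2}$ (Diakonikolas, Gopalan, Jaiswal, Servedio and Viola, 2010; Diakonikolas, Kane and Nelson, 2010).
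- If each of the $p$ constraints is a Boolean clause, then $k$ of order $\log^2(p/\epsilon)$ suffices (Bazzi, 2009; Razborov, 2009).
- For general constraints, the bounds we know of are polynomial in $p$, even in Gaussian space (Diakonikolas, Kane and Nelson, 2010; Gopalan, O'Donnell, Wu and Zuckerman, 2010).

Harsha, Klivans and Meka (2012) and O'Donnell, Servedio and Tan (2022) achieve polylogarithmic dependence on $p$. They do so for specially constructed distributions, not for all $k$-wise independent ones.

### 1.1 Our contributions

Write $\nu$ for the joint law of the summands and $\mu$ for the product of their marginal laws.

(i) For arbitrary $k$-wise independent vectors, we prove that
$$
\sup_{A\in\mathcal A^{re}}|\nu(S_n\in A)-\mu(S_n\in A)|\le C\,\frac{\log^2(epk)}{\sqrt k}.
$$
Hence every limit theorem for the maximum coordinate of an independent sum, whether the limit is Gaussian, Gumbel, Poisson or stable, remains true when $k\to\infty$ and $\log^4p=o(k)$.

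(ii) For bounded summands in the CLT regime, we reduce the requirement to $\log^3p=o(k)$. This is the exponent that governs the sample size under full independence.

(iii) If a vector shares its mixed moments up to order $k$ with a Gaussian vector having unit variances, we bound their distance over rectangles by $C\log^{3/2}(epk)/\sqrt k$. The correlation matrix may be singular.

(iv) The bounds behind (ii) and (iii) have exponentially small additive errors. From them we deduce a Cramér-type large deviation for the $\ell_\infty$ norm.

### 1.2 Organization of the paper

Section 2 fixes notation and states three lemmas. Section 3 contains the main results, Section 4 gives applications, and Section 5 treats large deviations. Section 6 outlines the argument and its relation to earlier work. Section 7 concludes. Complete proofs are in the supplementary material.

## 2. Preliminaries

### 2.1 Notation and Setting

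The $j$-th coordinate of $x\in\mathbb R^p$ is $x(j)$, and $\|x\|=\max_j|x(j)|$. Inequalities between vectors are coordinatewise, and $t+b$ means that the scalar $b$ is added to each coordinate of $t$. The letters $C,c$ denote positive absolute constants that may change from line to line.

We regard $X_1,\dots,X_n$ as the coordinate maps on $(\mathbb R^p)^n$. The measure $\mu$ is a product measure, and $\nu$ gives any $k\ge2$ of the $X_i$ the same joint law as $\mu$ does. Set
$$
F_\mu(t)=\mu(S_n\le t),\qquad F_\nu(t)=\nu(S_n\le t),\qquad V_j=\sum_{i=1}^n\mathbb E\min\{1,X_i(j)^2\}.
$$
Replacing $X_i$ by $(X_i,-X_i)\in\mathbb R^{2p}$ and taking monotone limits reduces rectangles to orthants $\{x\le t\}$.

A function has *degree at most $D$* if it is a finite sum of bounded measurable functions, each depending on at most $D$ of the $X_i$. Degrees add under multiplication, and
$$
\mathbb E_\nu f=\mathbb E_\mu f\quad\text{whenever $f$ has degree at most $k$.}\tag{2.1}
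$$
We write $\|f\|_2$ for the $L^2(\mu)$ norm and $f=\sum_{B\subseteq[n]}f_B$ for the orthogonal Hoeffding decomposition under $\mu$. For bounded $f$, the projection $f^{\le D}=\sum_{|B|\le D}f_B$ has degree at most $D$.

Besides textbook inequalities, the proofs use three published facts.

**(F1)** Let $g:\{\pm1\}^m\to\{0,1\}$ be a conjunction of functions that each depend on at most $w$ signs, so that $g$ is a CNF of width $w$. For $L\ge1$, its Fourier–Walsh coefficients satisfy $\sum_{|U|>CwL}\hat g(U)^2\le e^{-L}$. This follows from Håstad's switching lemma; see O'Donnell (2014, Theorem 4.22).

**(F2)** Let $g$ be the indicator of an intersection of $p$ halfspaces in $\{\pm1\}^m$, and let $s$ be uniform on this cube. If $s^{l}$ denotes $s$ with its $l$-th sign reversed, then $\sum_{l\le m}\mathbb P(g(s)\ne g(s^l))\le C\sqrt{m\log(ep)}$ (Kane, 2014).

**(F3)** If $G$ is a centered Gaussian vector in $\mathbb R^p$ with unit variances, then $\mathbb P(G\le t+b)-\mathbb P(G\le t)\le Cb\sqrt{\log(ep)}$ for $b\ge0$. This is Nazarov's inequality; see Chernozhukov, Chetverikov and Kato (2017, Lemma A.1).

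### 2.2 Anti-concentration Inequality

Since we assume no moments, we measure spread by the truncated variances $V_j$, as in the Kolmogorov–Rogozin inequality.

**Lemma 2.1.** *Suppose that $0$ is a median of every $X_i(j)$ and that $V_j=h>0$ for every $j$. Then for all $t\in\mathbb R^p$,*
$$
\mu\Big(-1<\max_j\{S_n(j)-t(j)\}\le0\Big)\le C\sqrt{\log(ep)/h}.
$$

This is a distribution-free form of the Littlewood–Offord theorem for polytopes of O'Donnell, Servedio and Tan (2022). We follow their use of (F2).

### 2.3 Smooth Approximation of the Maximum

We approximate a whole partition: the orthant, together with one cell for each constraint that can fail.

**Lemma 2.2.** *Let $h\ge L\ge\log(ep)$, suppose $\max_jV_j\le h$, and fix $t\in\mathbb R^p$. There are functions $\pi_0,\dots,\pi_p\ge0$ with sum $1$, and an integer $D$ with $h\le D\le ChL$, having the following properties.*

1. *For $b\ge CL$ and $1\le j\le p$,*
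$$
\mathbb E_\mu\big[\pi_j\mathbf 1\{S_n(j)\le t(j)-b\}\big]+\mathbb E_\mu\big[\pi_0\mathbf 1\{S_n(j)\ge t(j)+b\}\big]\le Ce^{-4L}.
$$
2. *For $0\le j\le p$, we have $\|\pi_j-\pi_j^{\le D}\|_2^2\le Ce^{-4L}$.*

*If in addition $\|X_i\|\le1$ almost surely for all $i$, one can take $D\le Ch$.*

An approximation in $L^2(\mu)$ alone says nothing about $\nu$, which may be singular with respect to $\mu$. The next lemma supplies the link. It shows that a low-degree function which is small on a halfspace under $\mu$ is small on a slightly smaller halfspace under $\nu$.

**Lemma 2.3.** *Let $D\ge L\ge1$. Let $W=\sum_i\xi_i$, where $\xi_i$ is a real function of $X_i$ and $\sum_i\mathbb E\min\{1,\xi_i^2\}\le D$. Let $P$ have degree at most $D$ and $\|P\|_2\le1$. If $k\ge CD$, then for all $s\in\mathbb R$ and $b\ge CL$,*
$$
\mathbb E_\nu\big[P^2\mathbf 1\{W\le s\}\big]\le2\,\mathbb E_\mu\big[P^2\mathbf 1\{W\le s+b\}\big]+Ce^{-4L}.
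$$

## 3. Main Results

### 3.1 Uniform Approximation

**Theorem 3.1.** *For all $n,p\ge1$, all $k\ge2$, and all $k$-wise independent random vectors $X_1,\dots,X_n\in\mathbb R^p$,*
$$
\sup_{A\in\mathcal A^{re}}|\nu(S_n\in A)-\mu(S_n\in A)|\le C\,\frac{\log^{1/2}(ep)\,\log^{3/2}(epk)}{\sqrt k}.
$$

The summands may be discrete, heavy-tailed or degenerate, and a few of them may dominate the sum.

**Remark 3.1 (Sharpness).** Take $n=k+1$, and let $\varepsilon$ be uniform on the vertices of $\{\pm1\}^n$ having an even number of negative entries. These signs are $k$-wise independent.

Their sum lies in $n-4\mathbb Z$. Under independence, some point of $n-2-4\mathbb Z$ has probability at least $c/\sqrt k$. Thus $k^{-1/2}$ cannot be improved, even for $p=1$.

Next, for each of the $2^k$ odd vertices $a$, impose the constraint $\langle a,\varepsilon\rangle\le n-1$, which excludes only $a$. The resulting orthant in dimension $p=2^k$ has probability $1$ under $\nu$ and $1/2$ under $\mu$. Thus $k>\log_2p$ is necessary for any bound below $1/2$. ⋄

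### 3.2 Non-uniform Approximation

In the next two results, a small shift of the threshold buys an exponentially small error.

**Theorem 3.2.** *Let $X_1,\dots,X_n$ be $k$-wise independent and centered, with $\|X_i\|\le\delta$ and $\max_j\operatorname{Var}S_n(j)\le1$. Let $L\ge\log(ep)$ and $k\ge CL$. Then, with $b=CL(\delta+k^{-1/2})$, for all $t\in\mathbb R^p$,*
$$
F_\mu(t-b)-Ce^{-L}\le F_\nu(t)\le F_\mu(t+b)+Ce^{-L}.
$$

**Theorem 3.3 (Method of moments).** *Let $G\sim N(0,\Sigma)$ with $\max_j\Sigma_{jj}\le1$. Let $Y$ be any random vector in $\mathbb R^p$ whose mixed moments of order at most $k$ equal those of $G$. Let $L\ge\log(ep)$ and $k\ge CL$. Then, with $b=CL/\sqrt k$, for all $t\in\mathbb R^p$,*
$$
\mathbb P(G\le t-b)-Ce^{-L}\le\mathbb P(Y\le t)\le\mathbb P(G\le t+b)+Ce^{-L}.
$$

### 3.3 Corollaries for Gaussian Approximation

**Corollary 3.1.** *Let $G$ be centered Gaussian with unit variances, and let $k\ge2$.*

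(a) *If $Y$ and $G$ have the same mixed moments up to order $k$, then*
$$
\sup_{A\in\mathcal A^{re}}|\mathbb P(Y\in A)-\mathbb P(G\in A)|\le C\,\frac{\log^{1/2}(ep)\log(epk)}{\sqrt k}.
$$

(b) *Let the $X_i$ be $k$-wise independent and centered, with $\|X_i\|\le\delta$ and $\operatorname{Cov}(S_n)=\operatorname{Cov}(G)$. Let $\Delta_\nu$ and $\Delta_\mu$ be the distances over $\mathcal A^{re}$ between $S_n$ and $G$ under $\nu$ and $\mu$. Then*
$$
\Delta_\nu\le\Delta_\mu+C\log^{1/2}(ep)\log(epk)\,(\delta+k^{-1/2}).
$$

*Proof.* Apply Theorems 3.3 and 3.2 in dimension $2p$ with $L=\log(epk)$, and remove the shift using (F3). If $k<CL$, both claims are trivial. ∎

For $\delta\le1$, Theorem 1 of Chernozhukov et al. (2026) gives $\Delta_\mu\le C\delta\log^{3/2}(ep)\sqrt{\log(e/\delta)}$. The usual normalization corresponds to $\delta=B/\sqrt n$. Part (b) then says that, up to logarithms of $n$, passing to $k$-wise independence only adds a term in which $k$ plays the role of the sample size.

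## 4. Applications

### 4.1 Polytopes on the Boolean Cube

**Corollary 4.1.** *Let $f$ be the indicator of an intersection of $p$ arbitrary halfspaces in $\{\pm1\}^n$. Let $0<\epsilon<1$ and*
$$
k\ge C\epsilon^{-2}\log(ep)\log^3(ep/\epsilon).
$$
*Then $\mathbb Ef$ under any $k$-wise independent uniform signs is within $\epsilon$ of its value under independent signs. Moreover, there are polynomials $f_-\le f\le f_+$ of degree at most $k$ with $\mathbb E(f_+-f_-)\le2\epsilon$ under the uniform law.*

*Proof.* Apply Theorem 3.1 to $X_i=\varepsilon_iv_i$, where $v_i(j)$ is the $i$-th weight of the $j$-th halfspace. The second claim is the linear programming dual of the first (Bazzi, 2009). ∎

Up to the powers of the logarithms, this contains both the halfspace theorem and Bazzi's theorem quoted in the introduction. Since $k$-wise independent signs can be generated from $O(k\log n)$ random bits, it gives a pseudorandom generator for all polytopes with seed length $O(\epsilon^{-2}\log^4(ep/\epsilon)\log n)$.

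### 4.2 The Bootstrap and Post-selection Inference

Fix data $Z_1,\dots,Z_n\in\mathbb R^p$ with mean $\bar Z$. The multiplier and empirical bootstraps use
$$
\Big\|n^{-1/2}\sum_iw_i(Z_i-\bar Z)\Big\|\qquad\text{and}\qquad\Big\|n^{-1/2}\sum_i(Z_{I_i}-\bar Z)\Big\|.
$$
Suppose the multipliers $w_i$, or the indices $I_i$, are only $k$-wise independent, with $k$ as in Corollary 4.1. By Theorem 3.1, the bootstrap distribution function changes by at most $\epsilon$, **for every data set**. The resulting $(1-\alpha)$-quantile therefore lies between the usual quantiles at levels $1-\alpha\pm\epsilon$. In particular, a single orthogonal array of strength $k$, fixed before the data are seen, can replace random resampling.

In post-selection inference over models with at most $s$ of $d$ covariates, $\log p\le Cs\log(ed)$. For fixed $\epsilon$, a strength of order $s^4\log^4(ed)$ is then sufficient, whatever the sample size and the design.

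## 5. Cramér-type Large Deviation

Let $G$ be centered Gaussian with unit variances. For $r\ge0$, put $L_r=r^2+\log(epk)$.

**Theorem 5.1.** (a) *If $Y$ and $G$ have the same mixed moments up to order $k$ and $(1+r)L_r\le c\sqrt k$, then*
$$
\left|\frac{\mathbb P(\|Y\|>r)}{\mathbb P(\|G\|>r)}-1\right|\le C\,\frac{(1+r)L_r}{\sqrt k}.
$$

(b) *In the setting of Corollary 3.1(b), suppose that $\beta:=(1+r)L_r(\delta+k^{-1/2})\le c$. Suppose also that $|\mu(\|S_n\|>u)/\mathbb P(\|G\|>u)-1|\le\alpha\le1$ whenever $|u-r|\le1$. Then*
$$
\left|\frac{\nu(\|S_n\|>r)}{\mathbb P(\|G\|>r)}-1\right|\le C(\alpha+\beta).
$$

When $\log^3p=o(k)$, the error in (a) vanishes throughout $r=o(k^{1/6})$. Part (b) transfers ratio theorems for bounded independent summands, such as that of Kuchibhotla, Mukherjee and Banerjee (2018), to $k$-wise independent ones.

## 6. Outline of the Proofs

**Step A: Partition.** We assign each point outside the orthant to the first constraint it violates, and then smooth the resulting cells. This decomposition, with an $L^2$ approximation of each cell, comes from Razborov's (2009) proof of Bazzi's theorem.

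**Step B: Low-degree approximation.** We delete the small entries of a random subset of the summands. Few large entries remain in that subset, so (F1) controls the dependence on it. Averaging over the subset gives Lemma 2.2. The separation into large and small entries parallels the head–tail decomposition for halfspaces in Diakonikolas, Gopalan et al. (2010). The passage from product spaces to the cube is in the spirit of Blais, O'Donnell and Wimmer (2010).

**Step C: One halfspace at a time.** In Razborov's argument each constraint is itself a low-degree polynomial, so the approximants can be made to vanish exactly where required. This is impossible for halfspaces. Lemma 2.3 replaces exact vanishing by smallness in $L^2(\nu)$. Its proof uses a band-limited step function, as in the mollification method of Kane, Nelson and Woodruff (2010). The dimension now enters only through a sum of $p$ exponentially small errors, as the following proposition shows.

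**Proposition 6.1.** *Let $\mu,\nu$ be any two probability measures on a common space, and let $S$ be an $\mathbb R^p$-valued map. Fix $t\in\mathbb R^p$ and $b,\eta>0$. Let $\pi_0,\dots,\pi_p\ge0$ and $P_0,\dots,P_p$ be two families of functions, each with sum $1$. Assume:*

(a) *for $1\le j\le p$, both $\mathbb E_\mu[\pi_j\mathbf 1\{S(j)\le t(j)-b\}]$ and $\mathbb E_\mu[\pi_0\mathbf 1\{S(j)\ge t(j)+b\}]$ are at most $\eta^2$;*

(b) *$\|P_j-\pi_j\|_{L^2(\mu)}\le\eta$ for all $j$, and $P_0$ has the same first two moments under $\mu$ and $\nu$;*

(c) *for every $P\in\{P_0,\dots,P_p\}$, every $W\in\{\pm S(1),\dots,\pm S(p)\}$ and every $s\in\mathbb R$,*
$$
\mathbb E_\nu[P^2\mathbf 1\{W\le s\}]\le2\,\mathbb E_\mu[P^2\mathbf 1\{W\le s+b\}]+\eta^2.
$$

*Then*
$$
\nu(S\le t-2b)\le\mu(S\le t+b)+Cp\eta,\qquad\nu(S\le t+2b)\ge\mu(S\le t-b)-Cp\eta.
$$

**Step D: Removing the shift.** We rescale each coordinate so that its truncated variance is of order $k/\log(epk)$, where this is possible, and apply Lemma 2.1.

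## 7. Summary and Future Directions

The probability that a sum lies in a rectangle is determined, up to a small error, by the joint laws of polylogarithmically many summands. A Gaussian maximum is likewise determined by polylogarithmically many moments.

We have not found the exact power of $\log p$. For a fixed small error in Theorem 3.1, the required order of independence lies between $\log p$ and $\log^4p$. It would also be useful to have a version of Theorem 3.3 that assumes small cumulants in place of exactly matching moments.

## References

Aronow, P. M. and Lopatto, P. (2026). Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.

Bazzi, L. (2009). Polylogarithmic independence can fool DNF formulas. *SIAM J. Comput.* 38.

Blais, E., O'Donnell, R. and Wimmer, K. (2010). Polynomial regression under arbitrary product distributions. *Machine Learning* 80.

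Bradley, R. C. and Pruss, A. R. (2009). A strictly stationary, N-tuplewise independent counterexample to the central limit theorem. *Stochastic Process. Appl.* 119.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2015). Comparison and anti-concentration bounds for maxima of Gaussian random vectors. *Probab. Theory Related Fields* 162.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. *Ann. Probab.* 45.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

Diakonikolas, I., Gopalan, P., Jaiswal, R., Servedio, R. and Viola, E. (2010). Bounded independence fools halfspaces. *SIAM J. Comput.* 39.

Diakonikolas, I., Kane, D. and Nelson, J. (2010). Bounded independence fools degree-2 threshold functions. *FOCS*.

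Gopalan, P., O'Donnell, R., Wu, Y. and Zuckerman, D. (2010). Fooling functions of halfspaces under product distributions. *CCC*.

Harsha, P., Klivans, A. and Meka, R. (2012). An invariance principle for polytopes. *J. ACM* 59.

Kane, D. (2014). The average sensitivity of an intersection of half spaces. *STOC*.

Kane, D., Nelson, J. and Woodruff, D. (2010). On the exact space complexity of sketching and streaming small norms. *SODA*.

Kuchibhotla, A. K., Mukherjee, S. and Banerjee, D. (2018). High-dimensional CLT: improvements, non-uniform extensions and large deviations. arXiv preprint.

Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge University Press.

O'Donnell, R., Servedio, R. and Tan, L.-Y. (2022). Fooling polytopes. *J. ACM* 69.

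Razborov, A. (2009). A simple proof of Bazzi's theorem. *ACM Trans. Comput. Theory* 1.

---

# Supplementary Material

## S.1 Proof of Lemma 2.1

We may assume that $h\ge C\log(ep)$ for a large $C$. All summands in this proof are independent.

Let $(X_i')$ be an independent copy of $(X_i)$, and let $\varepsilon_i$ be independent uniform signs. Put $v_i=(X_i-X_i')/2$. Then $S_n$ has the law of
$$
S(\varepsilon)=\tfrac12\sum_i(X_i+X_i')+\sum_i\varepsilon_iv_i.
$$
Set $e_{ij}=\min\{1,v_i(j)^2\}$. Because the medians vanish,
$$
\mathbb P(|X_i(j)-X_i'(j)|>u)\ge\tfrac12\mathbb P(|X_i(j)|>u)\qquad(u>0).
$$
Also $|v_i(j)|\le\max\{|X_i(j)|,|X_i'(j)|\}$. Hence $h/8\le\mathbb E\sum_ie_{ij}\le2h$. By Chernoff's bound, outside an event of probability $2pe^{-ch}$,
$$
h/16\le\sum_ie_{ij}\le4h\quad\text{for all }j.
$$
Condition on values of $(X_i,X_i')$ for which this holds.

Assign each index independently and uniformly to one of $m=\lfloor h/64\rfloor$ blocks $I_1,\dots,I_m$. Fix $j$, and put $d_l=\sum_{i\in I_l}e_{ij}$ and $\Psi=\sum_l\min\{1,d_l\}$. We have
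$$
\mathbb Ee^{-d_l}=\prod_i\Big(1-\frac{1-e^{-e_{ij}}}{m}\Big)\le e^{-4(1-1/e)}<0.1,
$$
so $\mathbb E\Psi\ge0.9m$. Moving index $i$ changes $\Psi$ by at most $e_{ij}$, and $\sum_ie_{ij}^2\le4h$. McDiarmid's inequality gives $\Psi\ge3m/4$ with probability at least $1-e^{-ch}$. In that case at least $m/2$ blocks have $d_l\ge1/2$.

For such a block, $T_{lj}=\sum_{i\in I_l}\varepsilon_iv_i(j)$ is symmetric and satisfies
$$
\mathbb ET_{lj}^2\ge\tfrac12,\qquad\mathbb ET_{lj}^4\le3(\mathbb ET_{lj}^2)^2.
$$
The Paley–Zygmund inequality yields $\mathbb P(T_{lj}\le-1/2)\ge1/24$. Given the partition, the blocks are independent. Therefore, with probability at least $1-2pe^{-ch}$, the following event $\mathcal G$ occurs: for every $j$, at least $m/96$ blocks have $T_{lj}\le-1/2$.

Let $g(\varepsilon)=\mathbf 1\{S(\varepsilon)\le t\}$, and let $\varepsilon^{(l)}$ be obtained by reversing all signs in $I_l$. Let $\mathcal B$ be the event in the lemma. On $\mathcal B$ we have $g(\varepsilon)=1$ and $S(\varepsilon)(j)>t(j)-1$ for some $j$. Reversing a block with $T_{lj}\le-1/2$ raises this coordinate by at least $1$, and so changes $g$. Thus
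$$
\frac m{96}\,\mathbb P(\mathcal B\cap\mathcal G)\le\sum_l\mathbb P\big(g(\varepsilon)\ne g(\varepsilon^{(l)})\big)\le C\sqrt{m\log(ep)}.
$$
For the last inequality, write $\varepsilon_i=s_l\varepsilon_i'$ for $i\in I_l$, with independent uniform signs $s_l$ and $\varepsilon_i'$. Given $\varepsilon'$ and the partition, $g$ is an intersection of $p$ halfspaces in $s$, so (F2) applies.

Finally, $pe^{-ch}\le C/\sqrt h$ for our range of $h$, which completes the proof. ∎

## S.2 Proof of Lemma 2.2

Define centered vectors $U_i$ by
$$
U_i(j)=X_i(j)\mathbf 1\{|X_i(j)|\le1\}-\mathbb E\big[X_i(j)\mathbf 1\{|X_i(j)|\le1\}\big].
$$
Let $R\subseteq[n]$ contain each index independently with probability $\theta=L/h$, independently of the summands. Put
$$
S^R=S_n-\sum_{i\in R}U_i.
$$
Let $f_{0,R}=\mathbf 1\{S^R\le t\}$. For $j\ge1$, let $f_{j,R}$ indicate that $j$ is the first index with $S^R(j)>t(j)$. Set $\pi_j=\mathbb E_Rf_{j,R}$. These functions are nonnegative and sum to $1$.

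**Proof of part 1.** Each of the two expectations is at most $\mathbb P(|\sum_{i\in R}U_i(j)|\ge b)$. The variables $\mathbf 1\{i\in R\}U_i(j)$ are independent, centered and bounded by $2$. Their variances sum to at most $\theta h=L$. Bernstein's inequality gives the claim.

**Proof of part 2.** Fix $j$ and write $f_R=f_{j,R}$. We first show that, for an integer $r\le CL^2$,
$$
\mathbb E_R\sum_{B:\,|B\cap R|>2r}\|(f_R)_B\|_2^2\le4e^{-5L}.\tag{S.1}
$$

Draw $X,X'$ independently from $\mu$. For $\varepsilon\in\{\pm1\}^R$, let $g(\varepsilon)$ be the value of $f_R$ when $X_i$ is replaced by $X_i'$ for exactly those $i\in R$ with $\varepsilon_i=-1$.

For $i\in R$, the coordinate $S^R(l)$ depends on $X_i$ only through $X_i(l)\mathbf 1\{|X_i(l)|>1\}$. Hence the $l$-th constraint involves at most
$$
N_l=\#\{i\in R:\max(|X_i(l)|,|X_i'(l)|)>1\}
$$
of the signs. Under the joint law of $(R,X,X')$, the count $N_l$ is a sum of independent indicators with mean at most $2L$. Consequently
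$$
\mathbb P\Big(\max_lN_l>10L\Big)\le p\,e^{2(e-1)L-10L}\le e^{-5L}.
$$
Outside this event, $g$ is a conjunction of functions of at most $10L$ signs each. By (F1), for a suitable integer $r$ of order $L^2$,
$$
\mathbb E\sum_{|J|>r}\hat g(J)^2\le2e^{-5L}.\tag{S.2}
$$

To relate this to the Hoeffding decomposition, consider a function $\phi=\phi_0+\phi_1$ of a single $X_i$, with $\phi_0$ constant and $\phi_1$ centered. Then
$$
\mathbb E\Big(\frac{\phi(X_i)-\phi(X_i')}2\Big)^2=\tfrac12\|\phi_1\|_2^2,\qquad
\mathbb E\Big(\frac{\phi(X_i)+\phi(X_i')}2\Big)^2=\phi_0^2+\tfrac12\|\phi_1\|_2^2.
$$
The coefficient $\hat g(J)$ applies the first operation for $i\in J$ and the second for $i\in R\setminus J$. Taking tensor products of these identities between quadratic forms gives, for fixed $J\subseteq R$,
$$
\mathbb E_{X,X'}\,\hat g(J)^2=\sum_{B\supseteq J}2^{-|B\cap R|}\|(f_R)_B\|_2^2.
$$
So the left side of (S.2) equals
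$$
\mathbb E_R\sum_B\|(f_R)_B\|_2^2\;\mathbb P\big(\mathrm{Bin}(|B\cap R|,\tfrac12)>r\big).
$$
The binomial probability is at least $1/2$ when $|B\cap R|>2r$. This proves (S.1).

We now average over $R$. Split $(\pi_j)_B=\mathbb E_R(f_R)_B$ according to whether $|B\cap R|>2r$. Apply Jensen's inequality to the first part and the Cauchy–Schwarz inequality to the second:
$$
\|(\pi_j)_B\|_2^2\le2\,\mathbb E_R\big[\|(f_R)_B\|_2^2\mathbf 1\{|B\cap R|>2r\}\big]+2\,\mathbb P(|B\cap R|\le2r)\,\mathbb E_R\|(f_R)_B\|_2^2.
$$
Summing over $|B|>D$ and using $\|f_R\|_2\le1$ gives
$$
\|\pi_j-\pi_j^{\le D}\|_2^2\le8e^{-5L}+2\,\mathbb P\big(\mathrm{Bin}(D,\theta)\le2r\big).
$$
Take $D=\lceil(4r+32L)/\theta\rceil$, so that $h\le D\le ChL$. By Chernoff's bound, the last probability is at most $e^{-\theta D/8}\le e^{-4L}$.

If $\|X_i\|\le1$ for all $i$, then $f_R$ does not depend on $(X_i)_{i\in R}$. In that case (S.1) holds with $r=0$, and the same choice gives $D\le Ch$. ∎

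## S.3 Proof of Lemma 2.3

**A band-limited step function.** Let $m=\lceil2L\rceil$ and consider the probability density
$$
\kappa(u)=c_m\Big(\frac{\sin(u/2m)}{u/2m}\Big)^{2m}.
$$
The power is at least $1/2$ on $[-1,1]$, so $c_m\le1$. The Fourier transform of $\kappa$ is bounded by $1$ and supported in $[-1,1]$. By Fourier inversion, $\kappa$ and all its derivatives are bounded by $1$.

Thus $\chi(w)=\int_{w-s}^\infty\kappa(u)\,du$ satisfies, for $b\ge2em$,
$$
\sup_{l\ge0}\|\chi^{(l)}\|_\infty\le1,\qquad
\tfrac12\mathbf 1\{w\le s\}\le\chi(w)\le\mathbf 1\{w\le s+b\}+Ce^{-4L}.\tag{S.3}
$$
The upper bound uses $\int_{2em}^\infty(2m/u)^{2m}du\le2e\cdot e^{-2m}$. It therefore suffices to prove
$$
\big|\mathbb E_\nu[P^2\chi(W)]-\mathbb E_\mu[P^2\chi(W)]\big|\le Ce^{-4D}.\tag{S.4}
$$

**A low-degree approximation with a low-degree error bound.** Put $A=\{i:|\xi_i|>1\}$ and $N=|A|$. Let $u_i$ be $\xi_i\mathbf 1\{|\xi_i|\le1\}$ minus its mean, and let $U=\sum_iu_i$. Then $W=a+\sum_{i\in A}\xi_i+U$ for a constant $a$.

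For an integer $M\ge1$ and $B\subseteq[n]$, define
$$
\Gamma(B)=\sum_{l<2M}\chi^{(l)}\Big(a+\sum_{i\in B}\xi_i\Big)\frac{U^l}{l!},\qquad
Q=\sum_{|B|<M}\mathbf 1\{B\subseteq A\}\sum_{B'\subseteq B}(-1)^{|B\setminus B'|}\Gamma(B').
$$
The function $Q$ has degree at most $3M$. Taylor's theorem and (S.3) give
$$
|\chi(W)-\Gamma(A)|\le\frac{U^{2M}}{(2M)!},\qquad
|\Gamma(B)|\le\sum_{l<2M}\frac{|U|^l}{l!}\le e^{2M}\Big(1+\Big(\frac U{2M}\Big)^{2M}\Big).
$$
If $N<M$, then $Q=\Gamma(A)$ by Möbius inversion. If $N\ge M$, we use $\binom Nl\le\binom NM\binom Ml$ for $l\le M$ to obtain
$$
|\Gamma(A)-Q|\le\Big(1+\sum_{l<M}2^l\binom Nl\Big)\max_B|\Gamma(B)|\le3^M\binom NM\max_B|\Gamma(B)|.
$$
Hence, at every point,
$$
|\chi(W)-Q|\le\mathcal R:=\frac{U^{2M}}{(2M)!}+(3e^2)^M\binom NM\Big(1+\Big(\frac U{2M}\Big)^{2M}\Big).
$$
Since $\binom NM=\sum_{|B|=M}\mathbf 1\{B\subseteq A\}$, the function $\mathcal R$ also has degree at most $3M$. If $k\ge2D+3M$, then (2.1) applies to both $P^2Q$ and $P^2\mathcal R$. The left side of (S.4) is then at most $2\,\mathbb E_\mu[P^2\mathcal R]$.

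**Bounding the error under $\mu$.** We have
$$
\frac{U^{2M}}{(2M)!}\le4^{-M}e^{2|U|},\qquad
\binom NM\le e^{-5M}(1+e^5)^N,\qquad
\Big(\frac U{2M}\Big)^{2M}\le e^{|U|}.
$$
Therefore
$$
\mathcal R\le3e^{-M}\big(e^{6N+2U}+e^{6N-2U}\big).
$$
Each of the two exponentials is a product $\prod_iw_i$, with $w_i=\exp(6\cdot\mathbf 1\{|\xi_i|>1\}\pm2u_i)\le e^{10}$.

Put $e_i=\mathbb E\min\{1,\xi_i^2\}$. Since $\mathbb P(|\xi_i|>1)\le e_i$, $\mathbb Eu_i=0$ and $\mathbb Eu_i^2\le e_i$, we have
$$
\mathbb Ew_i+\mathbb E(w_i-1)^2\le1+Ce_i.
$$
For a function $\phi=\phi_0+\phi_1$ of $X_i$, decomposed as in Section S.2, it follows that
$$
\mathbb E[w_i\phi^2]=\phi_0^2\,\mathbb Ew_i+2\phi_0\,\mathbb E[(w_i-1)\phi_1]+\mathbb E[w_i\phi_1^2]\le(1+Ce_i)\big(\phi_0^2+C\|\phi_1\|_2^2\big).
$$
Inequalities between positive semidefinite quadratic forms are preserved under tensor products. Since $P_B=0$ for $|B|>D$,
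$$
\mathbb E_\mu\Big[P^2\prod_iw_i\Big]\le e^{C\sum_ie_i}\sum_BC^{|B|}\|P_B\|_2^2\le e^{C_0D}
$$
for an absolute constant $C_0$. The choice $M=\lceil(C_0+4)D\rceil$ gives (S.4). ∎

## S.4 Proof of Proposition 6.1

We may assume that $p\eta\le1$. By (a) and (b), for $j\ge1$,
$$
\mathbb E_\mu[P_j^2\mathbf 1\{S(j)\le t(j)-b\}]\le4\eta^2,\qquad
\mathbb E_\mu[P_0^2\mathbf 1\{S(j)\ge t(j)+b\}]\le4\eta^2.
$$
Applying (c) with $W=S(j)$ and with $W=-S(j)$, we get
$$
\mathbb E_\nu[P_j^2\mathbf 1\{S(j)\le t(j)-2b\}]\le9\eta^2,\qquad
\mathbb E_\nu[P_0^2\mathbf 1\{S(j)\ge t(j)+2b\}]\le9\eta^2.\tag{S.5}
$$

**Upper bound.** Let $E=\{S\le t-2b\}$. Since $\mathbf 1_E=\sum_jP_j\mathbf 1_E$, Minkowski's inequality, (S.5) and (b) give
$$
\sqrt{\nu(E)}\le\|P_0\|_{L^2(\nu)}+3p\eta=\|P_0\|_{L^2(\mu)}+3p\eta\le\|\pi_0\|_{L^2(\mu)}+4p\eta.
$$
By (a), $\mathbb E_\mu\pi_0^2\le\mu(S\le t+b)+p\eta^2$. Squaring proves the first inequality.

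**Lower bound.** Let $E'=\{S\le t+2b\}$. Pointwise,
$$
\mathbf 1_{E'}\ge1-(1-P_0)^2-2|P_0|(1-\mathbf 1_{E'}).
$$
By (S.5) and the Cauchy–Schwarz inequality, the last term has $\nu$-expectation at most $6\sqrt p\,\eta$ in absolute value. By (b),
$$
\mathbb E_\nu(1-P_0)^2=\mathbb E_\mu(1-P_0)^2\le\mathbb E_\mu(1-\pi_0)+3\eta.
$$
Finally, $1-\pi_0=\sum_{j\ge1}\pi_j$, so (a) gives $\mathbb E_\mu(1-\pi_0)\le1-\mu(S\le t-b)+p\eta^2$. This proves the second inequality. ∎

## S.5 Proofs of the Results in Section 3

### S.5.1 A preliminary bound

Suppose that $h\ge L\ge\log(ep)$ and $\max_jV_j\le h$. Suppose also that either $k\ge C_1hL$, or $k\ge C_1h$ and $\|X_i\|\le1$ for all $i$. Here $C_1$ is a large absolute constant.

Take $\pi_j$ from Lemma 2.2 and put $P_j=\pi_j^{\le D}$. These functions sum to $1$ and satisfy $\|P_j\|_2\le1$. Lemma 2.2, identity (2.1) and Lemma 2.3 verify the assumptions of Proposition 6.1 with $b=CL$ and $\eta=Ce^{-2L}$. Since $p\le e^L$ and $t$ is arbitrary, we obtain, for an absolute constant $C_2\ge1$,
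$$
F_\mu(t-C_2L)-Ce^{-L}\le F_\nu(t)\le F_\mu(t+C_2L)+Ce^{-L}\qquad(t\in\mathbb R^p).\tag{S.6}
$$

### S.5.2 Proof of Theorem 3.1

It is enough to treat orthants. Put $L=\log(epk)$, $h=k/(C_1L)$ and $b=C_2L$. If $h<L$, then $L/\sqrt k\ge c$ and the claim is trivial. Assume therefore that $h\ge L$.

Translate the summands so that $0$ is a median of every $X_i(j)$. By right-continuity, we need only consider $t$ with $\mu(S_n(j)=t(j))=0$ for all $j$.

For each $j$, the function
$$
\sigma\mapsto\sum_i\mathbb E\min\{1,X_i(j)^2/\sigma^2\}
$$
is continuous on $(0,\infty)$ and tends to $0$ at infinity. Let $\mathcal J$ be the set of $j$ for which it takes the value $h$. For $j\in\mathcal J$, let $\sigma_j$ be a point where it does so.

For $j\notin\mathcal J$, the function stays below $h$. In this case choose $\sigma_j>0$ so small that
$$
\mu\big(|S_n(j)-t(j)|\le b\sigma_j\big)\le\frac1{pk}.
$$

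Divide the $j$-th coordinates of all the $X_i$ and of $t$ by $\sigma_j$. The event $\{S_n\le t\}$ is unchanged. Now $V_j\le h$ for all $j$, with equality on $\mathcal J$. By (S.6),
$$
\begin{aligned}
|F_\nu(t)-F_\mu(t)|&\le F_\mu(t+b)-F_\mu(t-b)+Ce^{-L}\\
&\le\mu\Big(-b<\max_{j\in\mathcal J}\{S_n(j)-t(j)\}\le b\Big)+\frac Ck,
\end{aligned}
$$
where the probability in the last line is omitted if $\mathcal J$ is empty.

Cover $(-b,b]$ by $\lceil2b\rceil$ unit intervals, and apply Lemma 2.1 to the coordinates in $\mathcal J$. The probability is at most
$$
Cb\sqrt{\frac{\log(ep)}h}\le C\,\frac{L^{3/2}\log^{1/2}(ep)}{\sqrt k}.
$$
This proves the theorem. ∎

### S.5.3 Proof of Theorem 3.2

Put $h=k/C_1$, so that $h\ge L$, and divide all summands by $\sigma=\delta+h^{-1/2}$. The rescaled summands satisfy $\|X_i\|\le1$ and $V_j\le\sigma^{-2}\le h$. Apply (S.6) and return to the original scale. ∎

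### S.5.4 Proof of Theorem 3.3

We apply Proposition 6.1 on $\mathbb R^p$, with $S(x)=x$ and with $\mu,\nu$ the laws of $G,Y$. In this proof, degree means ordinary polynomial degree. Put $D=\lfloor k/44\rfloor$, so that $D\ge L$, and let $\rho=e^{-2L/D}$.

Let $f_0=\mathbf 1\{x\le t\}$. For $j\ge1$, let $f_j$ indicate that $j$ is the first index with $x(j)>t(j)$. With $G'$ an independent copy of $G$, set
$$
\pi_j(x)=\mathbb Ef_j\big(\rho x+\sqrt{1-\rho^2}\,G'\big).
$$
Each coordinate of $(1-\rho)G-\sqrt{1-\rho^2}\,G'$ is centered Gaussian with variance at most $2(1-\rho)\le4L/D$. Hence assumption (a) holds with $b=CL/\sqrt D$ and $\eta=Ce^{-2L}$.

Let $P_j$ be the $L^2(\mu)$ projection of $\pi_j$ onto polynomials of degree at most $D$. We define it on the range of $\Sigma$ and extend it by orthogonal projection onto that range. Then $\sum_jP_j=1$ and $\|P_j\|_2\le1$. The Mehler operator multiplies the Hermite component of order $l$ by $\rho^l$, so
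$$
\|P_j-\pi_j\|_2\le\rho^D=e^{-2L}.
$$
Since $2D\le k$, assumption (b) follows.

For (c), put $W=\pm\sqrt D\,x(j)$, take $\chi$ from (S.3), and let $M=21D$. The Taylor polynomial of $\chi$ at $0$ of degree $2M-1$ differs from $\chi(W)$ by at most $W^{2M}/(2M)!$. Because $2D+2M\le k$, moment matching gives, for each $P\in\{P_0,\dots,P_p\}$,
$$
\big|\mathbb E_\nu[P^2\chi(W)]-\mathbb E_\mu[P^2\chi(W)]\big|\le\frac{2\,\mathbb E_\mu[P^2W^{2M}]}{(2M)!}.
$$
Gaussian hypercontractivity gives $\|P\|_{L^4(\mu)}^2\le3^D$, and we have $(\mathbb E_\mu W^{4M})^{1/2}\le(4MD)^M$. By the Cauchy–Schwarz inequality, the right side is at most
$$
2\cdot3^D\,(e^2D/M)^M\le2e^{-4D}.
$$
Together with (S.3), this verifies (c) with $b=CL/\sqrt D$. Proposition 6.1 now gives the theorem. ∎

## S.6 Proof of Theorem 5.1

Write $H(u)=\mathbb P(\|G\|>u)$, and let $\varphi$ and $\Phi$ be the standard normal density and distribution function.

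We first recall a bound on the hazard rate of $\|G\|$; compare Chernozhukov, Chetverikov and Kato (2015). List the almost surely distinct variables among $\pm G(1),\dots,\pm G(p)$ as $\zeta_1,\dots,\zeta_q$, with correlations $\rho_{jl}$. Conditioning on the maximal one shows that $\|G\|$ has density $\varphi(u)\psi(u)$, where
$$
\psi(u)=\sum_j\mathbb P\big(\zeta_l-\rho_{jl}\zeta_j\le(1-\rho_{jl})u\ \text{ for all }l\ne j\big).
$$
The function $\psi$ is nondecreasing, so $H(u)\ge\psi(u)(1-\Phi(u))$. For $u\ge0$, the hazard rate is therefore at most $\varphi(u)/(1-\Phi(u))\le1+u$. For $u<0$ it is zero. Consequently,
$$
\left|\frac{H(r\pm b)}{H(r)}-1\right|\le C(1+r)b\qquad\text{whenever }(1+r)b\le1.\tag{S.7}
$$
We also have $H(r)\ge2(1-\Phi(r))\ge ce^{-r^2}$, and so $e^{-L_r}\le CH(r)/k$.

For part (a), apply Theorem 3.3 to $(Y,-Y)$ with $L=L_r$ and all thresholds equal to $r$. The condition $k\ge CL_r$ follows from the hypothesis when $c$ is small. With $b=CL_r/\sqrt k$, we obtain
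$$
H(r+b)-CH(r)/k\le\mathbb P(\|Y\|>r)\le H(r-b)+CH(r)/k.
$$
Dividing by $H(r)$ and using (S.7) proves (a).

For part (b), apply Theorem 3.2 in the same way, with $b=CL_r(\delta+k^{-1/2})\le1$. The assumption on $\mu$ then gives
$$
(1-\alpha)H(r+b)-CH(r)/k\le\nu(\|S_n\|>r)\le(1+\alpha)H(r-b)+CH(r)/k.
$$
Another application of (S.7) completes the proof. ∎
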